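# Minimax Estimation of Transport Maps on Unknown Manifolds in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal transport maps are often estimated from two unpaired samples of size $n$. For smooth maps the minimax rate is known up to logarithmic factors. However, the estimators known to reach it are expensive, and their guarantees are stated in terms of the ambient dimension $D$. We show that the exact minimax rate can be attained in $O(n\log^4 n)$ operations for every smoothness $s>1$, and that this rate is governed by the dimension $d$ of the unknown manifold carrying the data. The squared risk has order $n^{-2s/(2s-2+d)}$ for $d\ge3$, $(\log n)/n$ for $d=2$, and $1/n$ for $d=1$. The estimator adapts to $s$ and $d$, and the densities need not be continuous. Following the approach of Yang and Dunson to regression, it works in the ambient space and never estimates the manifold. The constants depend on $D$, but the exponents do not.

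## 1. Introduction

Optimal transport maps are used to align populations that are observed without pairing, such as cells measured at two times. The statistical model is
$$X_1,\dots,X_n\sim\mu,\qquad Y_1,\dots,Y_n\sim\nu=(T_0)_\#\mu,\qquad T_0=\nabla\varphi_0, \tag{1.1}$$
where the observations are independent points of $\mathbb R^D$ and $\varphi_0$ is an unknown convex potential. The goal is to estimate $T_0$ in $L^2(\mu)$. The data often lie on a manifold $\mathcal M$ of dimension $d\ll D$. One would like an estimator that exploits both this structure and the smoothness of $T_0$, and that can be computed for large $n$.

For full-dimensional data and $s$-Hölder maps, Hütter and Rigollet [9] showed that the minimax squared risk is $n^{-2s/(2s-2+D)}\vee n^{-1}$, up to a power of $\log n$. Their implementation evaluates convex conjugates on a grid of $N^D$ points, where $N$ must grow with $n$. Divol, Niles-Weed and Pooladian [5] extended the statistical theory to general function classes. The plug-in estimators of [3, 11] exploit smoothness of the densities, and those of [11] are minimax without logarithms when $D\ge3$. They require solving a transport problem between two density estimates.

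Other work starts from computation. The entropic estimator of Pooladian and Niles-Weed [13] costs $O(n^2)$ per Sinkhorn iteration. Their risk bound, $n^{-(\bar s+1)/(2(D+\bar s+1))}\log n$ with $\bar s=s\wedge3$, is not minimax. Mordant [12] gives pointwise limit laws for this estimator. The kernel method of Vacher et al. [16] solves a semidefinite program and needs the smoothness to be large compared with the dimension. The recent estimator of [2] starts from an exact solution of the discrete transport problem. To our knowledge, it has remained open whether the minimax rate can be attained at all smoothness levels even in quadratic time.

We show that nearly linear time suffices, and that the rate adapts to an unknown manifold. We also determine the logarithmic factors in every dimension. The starting point is an idea of Yang and Dunson [17] for Gaussian process regression. A smoother with inverse bandwidth $a$ is defined on all of $\mathbb R^D$, but it has to approximate the truth only on $\mathcal M$, where it is described by local polynomials on about $a^d$ cells. Both its variance and the Hilbert norm needed for approximation are therefore governed by $d$. In our problem the norm bound also controls the running time. It shows that a ridge penalty of order $1/n$ is statistically harmless, and with this penalty a coordinate method converges in $O(\log n)$ passes over the data.

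Section 2 describes the estimator and states the main results. Section 3 treats unknown dimension and smoothness, and Section 4 gives examples. Section 5 states the lemmas on which the results rest, and Section 6 proves them. The appendix contains geometric facts and the proofs of the main theorems.

## 2. Transport Maps on Manifolds

### 2.1 Background

Adaptation to intrinsic dimension is known for transport costs [8], for regularized transport [7, 15], and for estimating a measure in Wasserstein distance [4]. Our target is the unregularized map.

Fix $D$, $\Lambda\ge1$ and $1<s_1\le s_2$. For $1\le d\le D$ and $s\in[s_1,s_2]$, let $\mathcal P(d,s)$ be the set of pairs $(\mu,\varphi_0)$ such that $\mathcal M=\operatorname{supp}\mu\subset[0,1]^D$ and the following conditions hold.

**(A1)** $\mu(B(x,r))\ge r^d/\Lambda$ for all $x\in\mathcal M$ and $0<r\le1$.

**(A2)** For all $x\in\mathcal M$, $r>0$ and functions $v$ that are $C^1$ near $\mathcal M$,
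$$\inf_{c\in\mathbb R}\int_{B(x,r)}(v-c)^2\,d\mu\le\Lambda r^2\int_{B(x,\Lambda r)}|\nabla v|^2\,d\mu .$$

**(A3)** On $[-2,3]^D$, we have $\nabla^2\varphi_0\succeq\Lambda^{-1}I$ and $\|\varphi_0\|_{C^{s+1}}\le\Lambda$.

Balls and gradients are those of $\mathbb R^D$. The $C^{s+1}$ norm bounds all derivatives of order at most $\lceil s\rceil$, and the $(s+1-\lceil s\rceil)$-Hölder seminorms of the highest ones.

Conditions (A1) and (A2) hold, for some $\Lambda$, whenever $\mu$ has a density bounded above and below on a compact connected Lipschitz submanifold, with or without boundary (Lemma 7.2). In (A3), it is enough that $\varphi_0$ be given on a convex neighborhood of $\mathcal M$ (Lemma 7.3). After rescaling, the case $d=D$ therefore contains the model of [9]. By the equality case of the Fenchel–Young inequality, $T_0$ is the unique optimal map from $\mu$ to $\nu$ for the squared Euclidean cost.

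Put $K=[-1,2]^D$ and
$$\varphi^*(y)=\max_{w\in K}\{\langle w,y\rangle-\varphi(w)\}.$$
The potential $\varphi_0$ minimizes the semi-dual criterion $\int\varphi\,d\mu+\int\varphi^*\,d\nu$. As in [5, 9], we use an empirical version of this criterion.

Throughout, $n$ is sufficiently large and $\|\cdot\|$ is the norm of $L^2(\mu)$. Constants, including those in $\lesssim$ and $O(\cdot)$, depend only on $(D,\Lambda,s_1,s_2)$. An operation is a real arithmetic operation, comparison, rounding, memory access or draw of a uniform index.

### 2.2 Transport estimation on a manifold

Let $\chi$ be the $D$-fold tensor product of the centered cubic B-spline. It is supported on $[-2,2]^D$, has Lipschitz second derivatives, and is a polynomial on each unit lattice cube. Its integer translates sum to one. Write $\chi_{jk}(x)=\chi(2^jx-k)$, and let $I_j$ be the set of $k\in\mathbb Z^D$ for which $\operatorname{supp}\chi_{jk}$ meets $K$.

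For an inverse bandwidth $a=2^J$, define the features
$$b_{jk\gamma}(x)=\frac{2^{-j}}{j}\,(2^jx-k)^\gamma\,\chi_{jk}(x),\qquad j_0\le j\le J,\quad k\in I_j,\quad|\gamma|\le\lceil s_2\rceil. \tag{2.1}$$
Let $b(x)$ be the vector of all features and put $\varphi_\theta=\langle\theta,b\rangle$. We restrict $\theta$ to a convex set $\Theta$, defined by two kinds of constraints.

1. For $j>j_0$, we require $|\theta_{jk\gamma}|\le C_1j2^{-js_1}$.
2. The coefficients of level $j_0$ are bounded by $C_2$. The function $\psi$ that they define satisfies $e^\top\nabla^2\psi(x)e\ge3/(4\Lambda)$ for all $(x,e)$ in a finite set $\mathcal N\subset K\times S^{D-1}$.

The quantities $C_1,j_0,C_2,\mathcal N$ are fixed in Section 6.1 and depend only on $(D,\Lambda,s_1,s_2)$. Thus $\Theta$ is the product of a box and a fixed polytope. By Lemma 5.1, every $\varphi_\theta$ with $\theta\in\Theta$ is $\kappa$-strongly convex on $K$, where $\kappa=1/(4\Lambda)$, and $b$ is $B_0$-Lipschitz for a constant $B_0$.

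The criterion is
$$F(\theta)=\frac1n\sum_{i=1}^n\{\varphi_\theta(X_i)+\varphi_\theta^*(Y_i)\}+\frac\lambda2|\theta|^2,\qquad\lambda=\frac{4B_0^2}{\kappa n}. \tag{2.2}$$
The penalty corresponds to a Gaussian process prior on the ambient space, with covariance proportional to $\langle b(x),b(x')\rangle$.

To minimize $F$, we keep a tentative preimage $w_i\in K$ of each $Y_i$. For $w=(w_1,\dots,w_n)$, put
$$g(w)=\frac1n\sum_{i=1}^n\{b(w_i)-b(X_i)\},\qquad\theta(w)=\operatorname{Proj}_\Theta\big(g(w)/\lambda\big). \tag{2.3}$$
Start from $w_i=X_i$, set $\tau=n^{-2}$, and repeat the following steps $\lceil4n\log n\rceil$ times.

1. Draw $i$ uniformly from $\{1,\dots,n\}$ and let $\theta=\theta(w)$.
2. Find $w'\in K$ with $\langle w',Y_i\rangle-\varphi_\theta(w')\ge\varphi_\theta^*(Y_i)-\tau$, by projected gradient ascent.
3. Replace $w_i$ by $w'$.

Let $\hat\theta$ be the final value of $\theta(w)$. The estimator is $\hat T_J=\nabla\varphi_{\hat\theta}$, which is itself the gradient of a strongly convex function. There are about $a^D$ coefficients, but only those touched by the algorithm are stored.

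### 2.3 Convergence rate and running time

Define
$$V_J=\sum_{j=0}^J2^{j(d-2)},\qquad
\epsilon_n^2=\begin{cases}1/n,&d=1,\\(\log n)/n,&d=2,\\n^{-2s/(2s-2+d)},&d\ge3.\end{cases}$$
Let $J^*=\lceil\frac12\log_2n\rceil$. Set $J_n=J^*$ if $d=1$, and $J_n=\lceil(\log_2n)/(2s-2+d)\rceil$ if $d\ge2$.

**Theorem 2.1.** *Let $(\mu,\varphi_0)\in\mathcal P(d,s)$ and $j_0\le J\le J^*$.*

1. *The estimator $\hat T_J$ is computed in $O(n\log^3n)$ operations. It can then be evaluated at any point of $K$ in $O(\log n)$ operations.*
2. *There is a constant $c>0$ such that, if $2^{Jd}\le cn/\log n$, then*
$$E\|\hat T_J-T_0\|^2\lesssim2^{-2Js}+V_J/n.$$
*In particular, $E\|\hat T_{J_n}-T_0\|^2\lesssim\epsilon_n^2$.*

The expectation includes the randomness of the algorithm. The manifold need not be smooth, however large $s$ is, because (A3) measures smoothness in the ambient space.

### 2.4 Lower bound

**Theorem 2.2.** *If $\Lambda\ge\Lambda_0(D,s_2)$, then*
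$$\inf_{\hat T}\ \sup_{\mathcal P(d,s)}E\|\hat T-T_0\|^2\gtrsim\epsilon_n^2,$$
*where the infimum is over all estimators, possibly randomized.*

For $d\ne2$ this is the lower bound of [9]. For $d=2$ it improves their bound $1/n$ by a logarithm. The theorem also applies to the observations that an algorithm actually reads. An algorithm that reads at most $m$ observations and attains the rate $\epsilon_n^2$ must have $m\gtrsim n$. Hence the running time in Theorem 2.1 is optimal up to logarithmic factors.

## 3. Adaptation to intrinsic dimension and smoothness

The estimator depends on $d$ and $s$ only through $J$. As in [17, Section 3.2], we tune it on held-out data. Suppose that each sample has size $2n$.

1. Compute $\hat T_J=\nabla\hat\varphi_J$ from the first halves, for $j_0\le J\le J^*$.
2. On the second halves $(\tilde X_i),(\tilde Y_i)$, compute to within $\tau$ the score
$$E_J=\frac1n\sum_{i=1}^n\{\hat\varphi_J(\tilde X_i)+\hat\varphi_J^*(\tilde Y_i)\}+\frac{J^*-J}{n}.$$
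3. Let $\hat J$ minimize the computed score, and return $\hat T_{CV}=\hat T_{\hat J}$.

The last term of the score prevents the loss of a factor $\log\log n$ when $d=1$.

**Theorem 3.1.** *The estimator $\hat T_{CV}$ is computed in $O(n\log^4n)$ operations. For all $1\le d\le D$ and $s\in[s_1,s_2]$,*
$$\sup_{\mathcal P(d,s)}E\|\hat T_{CV}-T_0\|^2\lesssim\epsilon_n^2.$$

The same computation estimates the transport cost.

**Corollary 3.2.** *Let $\hat W=n^{-1}\sum_i(|\tilde X_i|^2+|\tilde Y_i|^2)-2E_{\hat J}$. Then*
$$E|\hat W-W_2^2(\mu,\nu)|\lesssim n^{-1/2}+\epsilon_n^2.$$
*In particular, if $2s\ge d-2$, accuracy $\delta$ is reached with $O(\delta^{-2})$ observations and $O(\delta^{-2}\log^4(1/\delta))$ operations.*

## 4. Examples

### 4.1 Full-dimensional data

Take $d=D=10$ and $s=3$. The bound of [13] is $n^{-1/7}\log n$, at a cost at least quadratic in $n$. Theorem 3.1 gives the minimax rate $n^{-3/7}$ in $O(n\log^4n)$ operations.

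### 4.2 Transport of a Swiss roll

Let $\mu$ have a density bounded above and below on a two-dimensional Swiss roll in $\mathbb R^{100}$, and let $s=2$. The ambient rate would be $n^{-2/51}$. Theorem 3.1 gives $(\log n)/n$.

These comparisons concern the dependence on $n$, and we report no simulations. The constants in our time and risk bounds grow at least exponentially with $D$. The algorithm also needs $\Lambda$ and the range $[s_1,s_2]$ as input.

## 5. Auxiliary results

### 5.1 The ambient function class

Because $s_1>1$, the fine levels have a small total effect on the Hessian. Convexity therefore needs to be imposed only at the coarsest level.

**Lemma 5.1.** *There are constants $L$ and $B_0$ such that, for all $J\ge j_0$, $\theta\in\Theta$ and $x,x'\in K$,*
$$\kappa I\preceq\nabla^2\varphi_\theta(x)\preceq LI,\qquad|\varphi_\theta(x)|+|\nabla\varphi_\theta(x)|\le L,\qquad|b(x)-b(x')|\le B_0|x-x'|.$$

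### 5.2 Decentering function

The next lemma is the counterpart of [17, Lemma 5.2]. Approximation is needed only on $\mathcal M$, so fine-level coefficients away from $\mathcal M$ can be set to zero. This replaces $D$ by $d$ in the norm bound.

**Lemma 5.2.** *There is a nonrandom $\theta^\circ\in\Theta$ such that*
$$\sup_{\mathcal M}|\nabla\varphi_{\theta^\circ}-T_0|\lesssim2^{-Js},\qquad|\theta^\circ|^2\lesssim1+\sum_{j=1}^Jj^22^{j(d-2s)}\lesssim V_J.$$

### 5.3 The criterion on the manifold

The conjugate in (2.2) involves values of $\varphi_\theta$ off the manifold. A pointwise form of the stability bound of [9] reduces the analysis to $\mathcal M$. For $x\in\mathcal M$, let
$$\Delta_\theta(x)=\varphi_\theta(x)+\varphi_\theta^*(T_0(x))-\langle x,T_0(x)\rangle.$$
The map $T_0$ is injective, so the points $X_i'=T_0^{-1}(Y_i)$ form a second sample from $\mu$. Let $\mu_n$ and $\mu_n'$ be the empirical measures of $(X_i)$ and $(X_i')$.

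**Lemma 5.3.** *Uniformly in $\theta\in\Theta$ and $x\in\mathcal M$, we have $\Delta_\theta(x)\asymp|\nabla\varphi_\theta(x)-T_0(x)|^2$. Moreover,*
$$F(\theta)=\frac1n\sum_i\langle X_i',Y_i\rangle+(\mu_n-\mu_n')\varphi_\theta+\mu_n'\Delta_\theta+\frac\lambda2|\theta|^2. \tag{5.1}$$

### 5.4 Complexity on the manifold

Let $\mathbb H_J$ be the span of the features (2.1). Let $\mathcal Q_j$ be the set of half-open dyadic cubes of side $2^{-j}$ that meet $\mathcal M$. Each $v\in\mathbb H_J$ is a polynomial of bounded degree on each cube of $\mathcal Q_J$, and $\#\mathcal Q_J\lesssim2^{Jd}$ by Lemma 7.1. This is the count behind the entropy bound in [17, Lemma 5.4]. We apply it directly to quadratic forms, which avoids logarithmic losses.

**Lemma 5.4.** *There is a random variable $Z$ with $EZ^2\lesssim V_J/n$ such that*
$$|(\mu_n-\mu_n')v|\le Z\,\|\nabla v\|\qquad\text{for all }v\in\mathbb H_J.$$

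**Lemma 5.5.** *Suppose that $2^{Jd}\le cn/\log n$ for a small constant $c$. There are an event $\mathcal E$ with $P(\mathcal E^c)\lesssim1/n$ and a random variable $R\ge0$ with $ER\lesssim V_J/n$ such that, on $\mathcal E$,*
$$\|\nabla v\|^2\le4\mu_n'|\nabla v|^2+R$$
*for all $v\in\mathbb H_J$ whose Hessian has operator norm at most $L$ on $K$.*

### 5.5 Convergence of the algorithm

**Lemma 5.6.** *Conditionally on the data, $E[F(\hat\theta)-\min_\Theta F]\lesssim1/n$.*

The proof adapts the analysis of stochastic dual coordinate ascent [14]; see also [10]. Stochastic optimization of regularized transport duals was proposed in [6].

## 6. Proofs

### 6.1 Proof of Lemmas 5.1 and 5.2

*Step 1 (Local Taylor polynomials).* For $j\ge2$ and $k\in I_j$, the support of $\chi_{jk}$ lies in $[-2,3]^D$. Let $P_{jk}$ be the Taylor polynomial of $\varphi_0$ of degree $\lceil s\rceil$ at $2^{-j}k$. On $\operatorname{supp}\chi_{jk}$,
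$$|\nabla^i(P_{jk}-\varphi_0)|\lesssim2^{-j(s+1-i)},\qquad i=0,1,2. \tag{6.1}$$
Put $A_j=\sum_{k\in I_j}\chi_{jk}P_{jk}$. The functions $\chi_{jk}$ sum to one near $K$, and at most $4^D$ of them are nonzero at any point. By Leibniz's rule,
$$\sup_K|\nabla^i(A_j-\varphi_0)|\lesssim2^{-j(s+1-i)},\qquad i=0,1,2. \tag{6.2}$$

The B-spline refinement equation reads $\chi_{j-1,k}=\sum_l\rho_{l-2k}\chi_{jl}$, where $\rho$ is the tensor power of $(1,4,6,4,1)/8$. Here $\sum_k\rho_{l-2k}=1$, and $\rho_{l-2k}>0$ implies $\operatorname{supp}\chi_{jl}\subset\operatorname{supp}\chi_{j-1,k}$. Hence, for $j\ge3$, we have on $K$
$$A_j-A_{j-1}=\sum_{l\in I_j}\chi_{jl}R_{jl},\qquad R_{jl}=\sum_k\rho_{l-2k}(P_{jl}-P_{j-1,k}).$$
By (6.1), $|R_{jl}|\lesssim2^{-j(s+1)}$ on $\operatorname{supp}\chi_{jl}$. All norms on polynomials of bounded degree are equivalent, so the coefficients of $R_{jl}$ in the variable $2^jx-l$ obey the same bound. Consequently, on $K$,
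$$A_j-A_{j-1}=\sum_{l,\gamma}c_{jl\gamma}b_{jl\gamma},\qquad|c_{jl\gamma}|\le C_1j2^{-js}. \tag{6.3}$$
This defines $C_1$, which does not depend on $j_0$.

*Step 2 (Choice of $\Theta$).* Under the box constraints, level $j>j_0$ contributes $O(2^{-j(s_1-1)})$ to the $C^2$ norm of $\varphi_\theta$. Choose $j_0\ge2$ so large that these levels together change the Hessian by at most $1/(4\Lambda)$ in operator norm. By (6.2), we may also arrange that $\nabla^2A_{j_0}\succeq\frac3{4\Lambda}I$ on $K$ for every $\varphi_0$ satisfying (A3).

Choose $C_2$ to bound the coefficients of all such $A_{j_0}$. If a function $\psi$ of level $j_0$ has coefficients bounded by $C_2$, then $(x,e)\mapsto e^\top\nabla^2\psi(x)e$ has a bounded Lipschitz constant. Take the net $\mathcal N$ fine enough that the constraints imply $\nabla^2\psi\succeq\frac1{2\Lambda}I$ on all of $K$. The bounds on $\varphi_\theta$ in Lemma 5.1 follow. The bound on $b$ follows from
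$$\sum_{j,k,\gamma}|\nabla b_{jk\gamma}(x)|^2\lesssim\sum_{j\ge1}j^{-2}.$$

*Step 3 (Restriction to the manifold).* At level $j_0$, let $\theta^\circ$ be the coefficient vector of $A_{j_0}$. For $j>j_0$, put $\theta^\circ_{jl\gamma}=c_{jl\gamma}$ if $\operatorname{supp}\chi_{jl}$ meets $\mathcal M$, and zero otherwise. Then $\theta^\circ\in\Theta$ and $\varphi_{\theta^\circ}=A_J$ near $\mathcal M$, so (6.2) gives the approximation bound.

Level $j>j_0$ has $O(\#\mathcal Q_j)=O(2^{jd})$ nonzero coefficients. The norm bound follows from (6.3) and $j^22^{-2j(s-1)}\lesssim1$. ∎

### 6.2 Proof of Lemma 5.3

Let $e=T_0(x)-\nabla\varphi_\theta(x)$. Then
$$\Delta_\theta(x)=\max_{w\in K}\Big\{\langle w-x,e\rangle-\big[\varphi_\theta(w)-\varphi_\theta(x)-\langle\nabla\varphi_\theta(x),w-x\rangle\big]\Big\}.$$
The expression in square brackets lies between $\frac\kappa2|w-x|^2$ and $\frac L2|w-x|^2$. The first bound gives $\Delta_\theta(x)\le|e|^2/(2\kappa)$.

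Choose a constant $L'\ge L$ that bounds $|e|$ uniformly. Then $w=x+e/L'$ lies in $K$, and this choice gives $\Delta_\theta(x)\ge|e|^2/(2L')$. Finally, (5.1) follows by substituting the definition of $\Delta_\theta(X_i')$ into (2.2). ∎

### 6.3 Proof of Lemma 5.4

We use a trace computation of the kind familiar from random matching [1]. Give the space $\mathbb H_J/\{v:\|\nabla v\|=0\}$ the inner product $\int\langle\nabla v,\nabla v'\rangle\,d\mu$. Its dimension $m$ is $O(2^{Jd})$, by the count in Section 5.4.

If $\|\nabla v\|=0$, then $v$ is constant on $\mathcal M$ by (7.1). Thus $\operatorname{Var}_\mu(v)$ and $(\mu_n-\mu_n')v$ are well defined on the quotient. Choose an orthonormal basis $e_1,\dots,e_m$ that diagonalizes the variance, with $t_k=\operatorname{Var}_\mu(e_k)$ nonincreasing.

By (7.1), $t_1\lesssim1$. The conditions $\int_Q(v-\mu v)\,d\mu=0$ for $Q\in\mathcal Q_j$ define a subspace of codimension at most $\#\mathcal Q_j\lesssim2^{jd}$. On this subspace, (7.2) gives $\operatorname{Var}_\mu(v)\lesssim4^{-j}\|\nabla v\|^2$. The Courant–Fischer theorem therefore gives $t_k\lesssim k^{-2/d}$.

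Set $Z^2=\sum_k\{(\mu_n-\mu_n')e_k\}^2$. The asserted inequality follows from Cauchy–Schwarz, and
$$EZ^2=\frac2n\sum_{k\le m}t_k\lesssim\frac1n\sum_{k\le m}k^{-2/d}\lesssim\frac{V_J}n.\qquad∎$$

### 6.4 Proof of Lemma 5.5

Write $h=2^{-J}$.

*Step 1 (One cube).* Fix $Q\in\mathcal Q_J$ and rescale it to the unit cube. Let $\xi(x)\in\mathbb R^N$ be the vector of monomials of degree at most $\lceil s_2\rceil+3D$ in the rescaled variable, multiplied by $1_Q(x)$. Then $N$ is a constant and $|\xi|^2\le N$. Put $\Sigma=\mu(\xi\xi^\top)$ and $\hat\Sigma=\mu_n'(\xi\xi^\top)$.

The matrix $\Sigma$ may be singular, so we regularize it. For $u>0$, let $\eta=(\Sigma+uI/n)^{-1/2}\xi$. Then $|\eta|^2\le Nn/u$ and $\mu|\eta|^2\le N$. Each entry of $\eta\eta^\top$ is therefore bounded by $Nn/u$ and has second moment at most $N^2n/u$.

By Bernstein's inequality, with probability at least $1-2N^2e^{-c'u}$, every entry of $(\mu_n'-\mu)(\eta\eta^\top)$ is at most $1/(2N)$ in absolute value. In that case $\Sigma-\hat\Sigma\preceq\frac12(\Sigma+uI/n)$. It follows that $U_Q=n\,\lambda_{\max}(\Sigma-2\hat\Sigma)_+$ satisfies
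$$P(U_Q>u)\le2N^2e^{-c'u}. \tag{6.4}$$
Apply the inequality $\Sigma\preceq2\hat\Sigma+U_QI/n$ to the coefficient vector of each partial derivative of $v$. By equivalence of norms on polynomials over the whole cube,
$$\int_Q|\nabla v|^2d\mu\le2\int_Q|\nabla v|^2d\mu_n'+\frac{CU_Q}{n}\sup_Q|\nabla v|^2. \tag{6.5}$$

*Step 2 (Summation).* Choose $x_Q\in Q\cap\mathcal M$. Since $\nabla v$ is $L$-Lipschitz on $K$, condition (A1) gives
$$\sup_Q|\nabla v|^2\lesssim h^{-d}\int_{B(x_Q,h)}|\nabla v|^2d\mu+h^2.$$
The balls $B(x_Q,h)$ have bounded overlap. Summing (6.5), we obtain
$$\|\nabla v\|^2\le2\mu_n'|\nabla v|^2+\frac{C'\max_QU_Q}{nh^d}\|\nabla v\|^2+\frac{C'h^2}n\sum_QU_Q.$$
Take $\mathcal E=\{\max_QU_Q\le nh^d/(2C')\}$ and $R=2C'h^2\sum_QU_Q/n$. By (6.4), $ER\lesssim h^{2-d}/n\le V_J/n$. Also $P(\mathcal E^c)\lesssim h^{-d}e^{-c''nh^d}\lesssim1/n$ when $c$ is small enough. ∎

### 6.5 Proof of Lemma 5.6

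For $\theta\in\Theta$ and $w\in K^n$, define
$$\mathcal L(\theta,w)=\frac1n\sum_i\langle w_i,Y_i\rangle-\langle\theta,g(w)\rangle+\frac\lambda2|\theta|^2,\qquad G(w)=\min_{\theta\in\Theta}\mathcal L(\theta,w).$$
The minimizer is $\theta(w)$ from (2.3). Since $F(\theta)=\max_w\mathcal L(\theta,w)$, we have $G(w)\le\min_\Theta F$.

*Step 1 (One update).* Let $\theta=\theta(w)$ and $\delta_i=\varphi_\theta^*(Y_i)-\langle w_i,Y_i\rangle+\varphi_\theta(w_i)\ge0$. Then
$$F(\theta)-G(w)=\frac1n\sum_i\delta_i.$$
Suppose that $w_i$ is replaced by $w'$, and call the new state $w^+$. The function $z\mapsto\langle z,Y_i\rangle-\varphi_\theta(z)$ is $\kappa$-strongly concave on $K$. Its values at $w_i$ and $w'$ are within $\delta_i$ and $\tau$ of its maximum, respectively. Hence
$$|w'-w_i|^2\le4(\delta_i+\tau)/\kappa.$$
For any $\theta'\in\Theta$, strong convexity of $\mathcal L(\cdot,w)$ and the Lipschitz bound on $b$ give
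$$\begin{aligned}\mathcal L(\theta',w^+)&\ge G(w)+\frac\lambda2|\theta'-\theta|^2+\frac{\delta_i-\tau}n-\frac{B_0}n|\theta'-\theta|\,|w'-w_i|\\&\ge G(w)+\frac{\delta_i-\tau}n-\frac{2B_0^2(\delta_i+\tau)}{\kappa\lambda n^2}.\end{aligned}$$
By the choice of $\lambda$ in (2.2),
$$G(w^+)-G(w)\ge\frac{\delta_i-3\tau}{2n}. \tag{6.6}$$

*Step 2 (Iteration).* Let $w^t$ be the state after $t$ updates. Conditionally on the data, put
$$u_t=E[\min_\Theta F-G(w^t)],\qquad\Gamma_t=E[F(\theta(w^t))-G(w^t)].$$
Then $0\le u_t\le\Gamma_t$, and $\Gamma_0\lesssim1$ because the $\delta_i$ are bounded. Averaging (6.6) over $i$ gives
$$u_{t+1}\le u_t-\frac{\Gamma_t-3\tau}{2n}.$$
Since $\Gamma_t\ge u_t$, it follows that $u_t\le3\tau+e^{-t/(2n)}u_0$. Since $u_{t+1}\ge0$, it also follows that $\Gamma_t\le3\tau+2nu_t$. For $t=\lceil4n\log n\rceil$ and $\tau=n^{-2}$, these bounds give $\Gamma_t\lesssim1/n$. ∎

### 6.6 Proof of Theorem 3.1 and Corollary 3.2

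There are $O(\log n)$ candidates. Each costs $O(n\log^3n)$ operations to fit and, by Section 8.1, $O(n\log^2n)$ to score. This proves the time bound.

Condition on the fitted candidates. Let $\Delta_J$ be the function of Lemma 5.3 associated with $\hat\varphi_J$, and put
$$f_J=\hat\varphi_J-\varphi_0,\qquad r_J=\mu\Delta_J\asymp\|\hat T_J-T_0\|^2,\qquad\pi_J=(J^*-J)/n.$$
With $\tilde X_i'=T_0^{-1}(\tilde Y_i)$, the score decomposes as $E_J=S+\bar\zeta_J+\pi_J$, where
$$S=\frac1n\sum_i\{\varphi_0(\tilde X_i)-\varphi_0(\tilde X_i')+\langle\tilde X_i',\tilde Y_i\rangle\},\qquad\bar\zeta_J=\frac1n\sum_i\{f_J(\tilde X_i)-f_J(\tilde X_i')+\Delta_J(\tilde X_i')\}.$$
The summands of $\bar\zeta_J$ are independent and bounded, with mean $r_J$. Their variance is $O(r_J)$, by (7.1) and Lemma 5.3. Bernstein's inequality gives
$$P(|\bar\zeta_J-r_J|>r_J/2+u)\le2e^{-cnu},\qquad u>0.$$

Let $\Xi=\max_J(|\bar\zeta_J-r_J|-r_J/2-\pi_J)_+$. Then
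$$P(\Xi>u)\le2e^{-cnu}\sum_{J\le J^*}e^{-c(J^*-J)},$$
so $E\Xi\lesssim1/n$. For every $J$,
$$\tfrac12r_J-\Xi\le E_J-S\le\tfrac32r_J+2\pi_J+\Xi.$$
The index $J_n$ is among the candidates, and $E_{\hat J}\le E_{J_n}+2\tau$. Therefore
$$r_{\hat J}+|E_{\hat J}-S|\lesssim r_{J_n}+\pi_{J_n}+\Xi+\tau.$$

If $d=1$, then $\pi_{J_n}=0$. Otherwise $\pi_{J_n}\lesssim(\log n)/n\lesssim\epsilon_n^2$. By Theorem 2.1, the right side thus has expectation $O(\epsilon_n^2)$, which proves Theorem 3.1.

For the corollary, note that $n^{-1}\sum_i(|\tilde X_i|^2+|\tilde Y_i|^2)-2S$ is an average of bounded independent variables with mean $\int|x-T_0(x)|^2d\mu=W_2^2(\mu,\nu)$. ∎

# Appendix

## 7. Geometric Properties

### 7.1 Dyadic cubes

**Lemma 7.1.** *Under (A1) and (A2), we have $\#\mathcal Q_j\lesssim2^{jd}$ for $j\ge0$. For every $v$ that is $C^1$ near $\mathcal M$,*
$$\operatorname{Var}_\mu(v)\lesssim\|\nabla v\|^2, \tag{7.1}$$
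$$\sum_{Q\in\mathcal Q_j}\inf_c\int_Q(v-c)^2d\mu\lesssim4^{-j}\|\nabla v\|^2. \tag{7.2}$$

*Proof.* Choose $x_Q\in Q\cap\mathcal M$. For any constant $C$, the balls $B(x_Q,C2^{-j})$ have bounded overlap. For $C=1$ each has mass at least $2^{-jd}/\Lambda$, which gives the count. Condition (A2) with $r=2\sqrt D$ gives (7.1). For (7.2), apply (A2) to $B(x_Q,2\sqrt D\,2^{-j})\supset Q$ and sum over $Q$. ∎

### 7.2 Scope of the assumptions

By a compact Lipschitz submanifold we mean a compact set covered by finitely many relatively open sets $\Phi(U)$, where $\Phi$ is bi-Lipschitz and $U\subset\mathbb R^d$ is a ball or half-ball. Compact $C^1$ submanifolds and closures of bounded Lipschitz domains are examples.

**Lemma 7.2.** *Let $\mathcal M$ be a compact connected Lipschitz submanifold. If $\mu$ has a density bounded above and away from zero with respect to $d$-dimensional Hausdorff measure on $\mathcal M$, then (A1) and (A2) hold for some $\Lambda$.*

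*Proof.* In each chart, $\mu$ is comparable to Lebesgue measure. This gives (A1).

There is $r_0>0$ such that, for $r\le r_0$, the set $B(x,r)\cap\mathcal M$ lies in a single chart. Let $C$ be its bi-Lipschitz constant. The convex set $U\cap B(\Phi^{-1}(x),Cr)$ has an image that contains $B(x,r)\cap\mathcal M$ and is contained in $B(x,C^2r)$. The Poincaré inequality on convex sets, applied to $v\circ\Phi$, gives (A2) for $r\le r_0$.

By connectedness, any two charts are linked by a chain of overlaps of positive measure. Their Poincaré inequalities therefore combine into a global one. This gives (A2) for $r>r_0$, once $\Lambda$ is large enough that $\Lambda r_0>\operatorname{diam}\mathcal M$. ∎

**Lemma 7.3.** *Let $H$ be the convex hull of $\mathcal M$. Suppose that $\varphi$ satisfies the bounds in (A3) on the $r$-neighborhood of $H$. Then some $\varphi_0$ satisfies (A3), with a larger constant depending on $r$, and has $\nabla\varphi_0=\nabla\varphi$ on $\mathcal M$.*

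*Proof.* Approximating supporting half-spaces by large balls, choose finitely many balls $B(z_i,R_i)\supset H$ with the following property. Every point of $[-2,3]^D$ at distance at least $r/3$ from $H$ is at distance at least $r/6$ from one of the balls.

The function $\psi(x)=\sum_i(|x-z_i|^2-R_i^2)_+^{\lceil s_2\rceil+3}$ is convex and $C^{s+1}$, and its gradient vanishes on $H$. Its Hessian is uniformly positive definite at the points just described. Let $\eta$ be a smooth cutoff equal to one within distance $r/2$ of $H$ and supported within distance $3r/4$. Take $\varphi_0=\eta\varphi+A\psi$ with $A$ sufficiently large. ∎

## 8. Proofs of the main results

### 8.1 Proof of Theorem 2.1

*Step 1 (Running time).* Store $g(w)$ in a forest whose nodes are pairs $(j,k)$. The parent of $(j,k)$ is $(j-1,\lfloor k/2\rfloor)$, and absent nodes represent zero. Initially $g(w)=0$.

Call $(j,k)$ active at $x$ if $|2^jx-k|_\infty<2$. Only active nodes contribute to $b(x)$ and $\nabla b(x)$. There are at most $4^D$ of them at each level, and the parent of an active node is active. Hence all nodes active at $x$ can be found or created in $O(J)$ operations.

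For $j>j_0$, a coordinate of $\theta(w)$ is obtained, when needed, by clipping the corresponding coordinate of $g(w)/\lambda$. At level $j_0$ we project onto a fixed polytope. This is a fixed piecewise affine map, so it costs $O(1)$ operations. Evaluating $\varphi_{\theta(w)}$ or its gradient therefore costs $O(J)$ operations. Updating $g(w)$ after one $w_i$ changes has the same cost.

By Lemma 5.1, the map
$$z\mapsto\operatorname{Proj}_K\big\{z+(Y_i-\nabla\varphi_\theta(z))/L\big\}$$
is a contraction on $K$ with factor $1-\kappa/L$. Its fixed point attains $\varphi_\theta^*(Y_i)$. The objective has a bounded Lipschitz constant, so $O(\log n)$ iterations reach accuracy $\tau$. One update thus costs $O(J\log n)$ operations, and all updates together cost $O(n\log^3n)$.

*Step 2 (Risk).* Let $v=\varphi_{\hat\theta}-\varphi_{\theta^\circ}$ and $\Gamma=F(\hat\theta)-\min_\Theta F$. Inserting $F(\hat\theta)\le F(\theta^\circ)+\Gamma$ into (5.1) gives
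$$\mu_n'\Delta_{\hat\theta}\le(\mu_n'-\mu_n)v+\mu_n'\Delta_{\theta^\circ}+\frac\lambda2|\theta^\circ|^2+\Gamma.$$
By Lemmas 5.2–5.4 and the triangle inequality,
$$\mu_n'|\nabla v|^2\lesssim Z\|\nabla v\|+2^{-2Js}+V_J/n+\Gamma.$$
By Lemma 5.1, the function $v$ satisfies the hypothesis of Lemma 5.5. On $\mathcal E$, that lemma and Young's inequality give
$$\|\nabla v\|^2\lesssim Z^2+R+2^{-2Js}+V_J/n+\Gamma.$$
On $\mathcal E^c$, $\|\nabla v\|$ is bounded by a constant. Taking expectations and using Lemmas 5.4–5.6, we get $E\|\nabla v\|^2\lesssim2^{-2Js}+V_J/n$. By Lemma 5.2, the same bound holds for $E\|\hat T_J-T_0\|^2$.

Finally, $V_J$ has order $1$, $J$ and $2^{J(d-2)}$ for $d=1$, $d=2$ and $d\ge3$, respectively. Since $s\ge s_1>1$, we have $j_0\le J_n\le J^*$ and $2^{J_nd}\le cn/\log n$ for large $n$. Substituting $J=J_n$ gives the rate $\epsilon_n^2$. ∎

### 8.2 Proof of Theorem 2.2

We use Assouad's method on $\mathcal M=[0,1]^d\times\{0\}^{D-d}$, which we identify with $[0,1]^d$. Write $\|\cdot\|_2$ for the Lebesgue $L^2$ norm on this cube.

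*Step 1 (Reduction).* Let $g_1,\dots,g_N$ be smooth functions on $\mathbb R^d$ whose gradients are orthonormal on the cube. Assume that $\partial_ig_k=0$ whenever $x_i\in\{0,1\}$. For $\sigma\in\{-1,1\}^N$, put
$$t_k=\frac{c}{\sqrt n\,\|\nabla^2g_k\|_2},\qquad v_\sigma=\sum_k\sigma_kt_kg_k,\qquad\varphi_\sigma(x)=\tfrac12|x|^2+v_\sigma(x_1,\dots,x_d).$$
Suppose that $\|v_\sigma\|_{C^{s+1}}\lesssim c$ for every $\sigma$, and take $c$ small.

Then $T_\sigma=\mathrm{id}+\nabla v_\sigma$ is a diffeomorphism of $\mathbb R^d$. Its $i$th coordinate is increasing in $x_i$ and equals $x_i$ when $x_i\in\{0,1\}$. Hence $T_\sigma$ maps the cube onto itself. Let $\mu_\sigma$ have density $\det(I+\nabla^2v_\sigma)\in[\frac12,2]$ on the cube. Then $T_\sigma$ pushes $\mu_\sigma$ to the uniform law, and $(\mu_\sigma,\varphi_\sigma)\in\mathcal P(d,s)$ for $\Lambda\ge\Lambda_0$.

If $\sigma$ and $\sigma'$ differ only in coordinate $k$, then
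$$\chi^2(\mu_\sigma,\mu_{\sigma'})\lesssim t_k^2\|\nabla^2g_k\|_2^2=c^2/n.$$
The law of the $Y_i$ does not depend on $\sigma$. For small $c$, the two laws of the data are therefore within $1/2$ in total variation.

Given $\hat T$, retain its first $d$ coordinates and let $\hat\sigma_k$ be the sign of $\int\langle\hat T-\mathrm{id},\nabla g_k\rangle\,dx$. Bessel's inequality gives
$$\|\hat T-T_\sigma\|_{L^2(\mu_\sigma)}^2\ge\frac12\sum_kt_k^2\,1\{\hat\sigma_k\ne\sigma_k\}.$$
For uniformly random $\sigma$, each sign is wrong with probability at least $1/4$. The minimax risk is thus at least $\frac18\sum_kt_k^2$.

*Step 2 ($d\ne2$).* Fix $g\in C_c^\infty((0,1)^d)$ with $\|\nabla g\|_2=1$, and put
$$g_k(x)=m^{d/2-1}g(mx-k),\qquad k\in\{0,\dots,m-1\}^d.$$
The supports are disjoint and $t_k\asymp c/(m\sqrt n)$. Hence
$$\|v_\sigma\|_{C^{s+1}}\lesssim c\,m^{s-1+d/2}/\sqrt n,\qquad\sum_kt_k^2\asymp m^{d-2}/n.$$
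Take $m=1$ if $d=1$, and $m=\lfloor n^{1/(2s-2+d)}\rfloor$ if $d\ge3$.

*Step 3 ($d=2$).* In this case each dyadic range of frequencies contributes equally, so we use many of them. For $1\le k_1,k_2\le m$, put
$$g_k(x)=\frac{2}{\pi|k|}\cos(\pi k_1x_1)\cos(\pi k_2x_2).$$
These functions satisfy the conditions of Step 1, and $t_k\asymp c/(|k|\sqrt n)$. With $m=\lfloor n^{1/(2s+2)}\rfloor$,
$$\|v_\sigma\|_{C^{s+1}}\lesssim\sum_kt_k|k|^s\lesssim c\,m^{s+1}/\sqrt n\le c.$$
Finally,
$$\sum_kt_k^2\asymp\frac1n\sum_k|k|^{-2}\asymp\frac{\log n}n.\qquad∎$$
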